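\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\II}{\mathbb I}
\newcommand{\JJ}{\mathbb J}
\newcommand{\sH}{\mathscr H}
\newcommand{\sL}{\mathscr L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\IE}{\mathcal I_{\mathrm{Eis}}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Bun}{\mathrm{Bun}}
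\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ft}{{}^{\tau}}
\newcommand{\cHom}{\mathcal Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\inst}{inst}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A direct proof of the higher Gross--Zagier formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yun and Zhang proved that the even central derivatives of the quadratic base change $L$-function of an everywhere unramified cuspidal representation of $\mathrm{PGL}_2$ over a function field are self-intersection numbers of Heegner--Drinfeld cycles on moduli stacks of shtukas. We give a short proof of their theorem, in both its cycle-theoretic and its cohomological form, by computing the intersection of the cycle with each of its Hecke translates. The isolated points contribute a weighted count of walks on divisors. The excess term is deduced from the isolated ones by a Chern class identity.
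\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The higher Gross--Zagier formula of Yun and Zhang \cite{YZ} gives a geometric meaning to every Taylor coefficient at the center of certain $L$-functions over a function field. The $r$-th coefficient is a self-intersection number on a moduli stack of rank two shtukas with $r$ legs. For $r=0$ this is Waldspurger's formula \cite{Wa}, and the general statement is modelled on that of Gross and Zagier \cite{GZ}. This paper gives a short proof of the formula in the full generality of \cite{YZ}.

The proof in \cite{YZ} converts intersection numbers into traces on the cohomology of a Hitchin-type fibration, using a $K$-theoretic ``octahedron lemma'', and then compares two perverse sheaves. This handles Hecke operators of large degree. The other operators are reached through a finiteness theorem for the cohomology of shtukas. We show that the intersection numbers can instead be computed outright, for all Hecke operators. Our proof of the cycle-theoretic formula uses no \'etale cohomology.

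We begin with the statements.

\subsection{Some notation}
Fix a finite field $k=\mathbb F_q$ of odd characteristic and an \'etale double cover $\nu:X'\to X$ of smooth, proper, geometrically connected curves over $k$, with involution $\sigma$ and function fields $F'/F$. The genera are $2g-1$ and $g$. We write $\Pic(X)$ for the Picard group, $\Pic_X$ for the Picard stack, and $\omega_X$ for the canonical bundle, and we put $|\omega_X|=q^{2-2g}$. The quadratic character $\eta$ of $\Pic(X)$ attached to $\nu$ is nontrivial on $\Pic^0(X)$, and its kernel is the group of norms from $X'$.

Let $G=\mathrm{PGL}_2$, so that $\Bun_G(k)$ is the groupoid of rank two bundles on $X$ up to twist. Let $\cA$ be the space of finitely supported $\Q$-valued functions on it. The spherical Hecke algebra $\sH$ over $\Q$ has a basis $h_D$, indexed by the effective divisors on $X$. The value $(h_D\phi)(\cE)$ is the sum of $\phi(\cE')$ over the subsheaves $\cE'\subset\cE$ for which the determinant of the inclusion has divisor $D$. The algebra $\sH$ is freely generated by the $h_x$, for $x$ a closed point. With $q_x=q^{\deg x}$, the \emph{Eisenstein ideal} $\IE$ is the kernel of
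\[
\sH\longrightarrow\Q[\Pic(X)],\qquad h_x\longmapsto[\cO(x)]+q_x[\cO(-x)].
\]

\subsection{$L$-functions}
Throughout, $\pi$ is an everywhere unramified cuspidal representation of $G$, that is, a simple $\sH$-submodule $\cA_\pi$ of the space of cusp forms in $\cA$. It determines a maximal ideal $\fm_\pi$, a number field $E_\pi=\sH/\fm_\pi$ and a character $\lambda_\pi:\sH\to E_\pi$. For a character $\chi$ of $\Pic(X)$, the usual Euler products expand as
\begin{align}
L(\pi\otimes\chi,s+\tfrac12)&=\sum_{D\ge0}\chi(D)\lambda_\pi(h_D)\,q^{-(s+1)\deg D},\label{Lstd}\\
\zeta_X(s)L(\pi,\Ad,s)&=\zeta_X(2s)\sum_{D\ge0}\lambda_\pi(h_D)^2\,q^{-(s+1)\deg D}.\label{Lad}
\end{align}
The normalized base change $L$-function is
\[
\sL(\pi_{F'},s+\tfrac12)=q^{4(g-1)s}\,\frac{L(\pi,s+\frac12)\,L(\pi\otimes\eta,s+\frac12)}{L(\pi,\Ad,1)}\in E_\pi[q^{s},q^{-s}].
\]
From now on $r\ge0$ is \emph{even}. We put
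\[
\Lambda_r(\pi)=\frac{|\omega_X|}{2(\log q)^r}\,\sL^{(r)}(\pi_{F'},1/2)\in E_\pi .
\]

\subsection{The Heegner--Drinfeld cycles}
Fix $\mu\in\{\pm1\}^r$ with $\sum\mu_i=0$. For a curve $C$ and a $k$-scheme $S$, write $\ft(-)$ for pullback by $\mathrm{id}_C\times\Fr_S$. A \emph{shtuka} of type $\mu$ on $C$, with legs $x_1,\dots,x_r\in C(S)$, consists of vector bundles $\cE_0,\dots,\cE_r$ on $C\times S$, an isomorphism $\cE_r\cong\ft\cE_0$, and inclusions $\cE_{i-1}\subset\cE_i$ (if $\mu_i=1$) or $\cE_{i-1}\supset\cE_i$ (if $\mu_i=-1$) whose cokernels are line bundles on the graphs of the $x_i$.

Let $\Sht'_G$ classify points $x'_1,\dots,x'_r$ of $X'$ together with a rank two shtuka on $X$ with legs $x_i=\nu(x'_i)$, modulo twisting by the groupoid $\Pic_X(k)$. It is a separated Deligne--Mumford stack, smooth of relative dimension $r$ over $X'^r$ \cite{Dr87,Va}. Let $\Sht_T$ classify rank one shtukas on $X'$, again modulo $\Pic_X(k)$. By Lang's theorem it is proper and \'etale over $X'^r$. Direct image under $\nu$ gives $\theta:\Sht_T\to\Sht'_G$, and the \emph{Heegner--Drinfeld cycle} is
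\[
Z=\theta_*[\Sht_T]\in\mathrm{Ch}_{c,r}(\Sht'_G)_\Q .
\]
This Chow group of proper $r$-cycles has a $\Q$-valued intersection pairing $(\cdot,\cdot)$ and a self-adjoint action of $\sH$, which we construct in \S\ref{s:hecke}.

\subsection{Main results: cycle-theoretic version}
Let $W$ be the quotient of $\sH\cdot Z$ by the radical of the pairing on $\sH\cdot Z$. Let $W_{\mathrm{Eis}}$ and $W_\pi$ be the submodules killed by $\IE$ and by $\fm_\pi$.

\begin{thm}[{\cite[Theorem 1.1]{YZ}}]\label{th:W}
The module $W$ is the orthogonal direct sum of $W_{\mathrm{Eis}}$ and the $W_\pi$, and $\dim_{E_\pi}W_\pi\le1$.
\end{thm}

Let $Z_\pi$ be the component of $Z$ in $W_\pi$. Define an $E_\pi$-valued pairing on $W_\pi$ by requiring $\Tr_{E_\pi/\Q}\bigl(a\,(w,w')_\pi\bigr)=(aw,w')$ for all $a\in E_\pi$.

\begin{thm}[{\cite[Theorem 1.2]{YZ}}]\label{th:cycle}
For every $\pi$ and every even $r\geq0$,
\[
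(Z_\pi,Z_\pi)_\pi=\frac{|\omega_X|}{2(\log q)^r}\,\sL^{(r)}(\pi_{F'},1/2).
\]
\end{thm}

Both theorems are proved in \S\ref{ss:pfcycle}.

\subsection{Main results: cohomological version}
Let $\ell\nmid q$ be a prime, let $\sH_\ell=\sH\otimes\Ql$, and let $V=H^{2r}_c(\Sht'_G\otimes\bar k,\Ql)(r)$, with its cup product pairing.

\begin{thm}[{\cite[Theorem 1.5]{YZ}}]\label{th:V}
There is an orthogonal decomposition $V=V_{\mathrm{Eis}}\oplus\bigoplus_\fm V_\fm$ of $\sH_\ell$-modules in which $V_{\mathrm{Eis}}$ is killed by a power of $\IE$, the index $\fm$ runs over finitely many maximal ideals not containing $\IE$, and $V_\fm$ is finite-dimensional and killed by a power of $\fm$.
\end{thm}

A place $\lambda\mid\ell$ of $E_\pi$ gives a maximal ideal $\fm=\ker(\sH_\ell\to E_{\pi,\lambda})$. Let $Z_{\pi,\lambda}$ be the component of the cycle class of $Z$ in $V_\fm$ (zero if $\fm$ does not occur). By Hensel's lemma $V_\fm$ is an $E_{\pi,\lambda}$-vector space, and its pairing lifts as above to an $E_{\pi,\lambda}$-valued one.

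\begin{thm}[{\cite[Theorem 1.6]{YZ}}]\label{th:coh}
We have $(Z_{\pi,\lambda},Z_{\pi,\lambda})_{\pi,\lambda}=\Lambda_r(\pi)$.
\end{thm}

The proof is in \S\ref{ss:pfcoh}. Theorem \ref{th:V} serves only to define $Z_{\pi,\lambda}$, and we prove it in Appendix \ref{app}.

\subsection{Outline of the proof}

\subsubsection{Basic strategy}
As in \cite{YZ}, we compare $\II_r(f)=(Z,fZ)$ with the $r$-th derivative $\JJ_r(f)$ of the distribution in Jacquet's relative trace formula \cite{Ja}. We show that for \emph{every} effective divisor $D$,
\begin{equation}\label{outline}
\II_r(h_D)=\sum_{\substack{a,b\in H^0(X,\cO(D))\\ a-b=1}}\rho_0(a)\rho_r(b)=\JJ_r(h_D),
\end{equation}
where $\rho_r$ is an explicit divisor sum. The main theorems follow by applying an idempotent.

\subsubsection{The analytic side}
The second equality in \eqref{outline} is a count of $2\times2$ matrices. Combined with the Fourier expansion of a cusp form, the Eisenstein ideal provides the idempotent, so the continuous spectrum is never needed.

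\subsubsection{The geometric side}
The first equality rests on three observations.
\begin{enumerate}
\item Inside the stack of pairs of shtukas with the same legs, a Hecke correspondence is locally cut out by $r$ equations, one for each leg. So isolated points of intersection count with their lengths, and the remaining components contribute a top Chern class.
\item The isolated points, which are those with $b\ne0$, correspond to walks on the set of lifts of $\dv(b)$ to $X'$. A weighted B\'ezout formula gives the length at each point, even when $\dv(b)$ is not reduced.
\item The term $b=0$ is a polynomial in $d=\deg D$. For large $d$ the sum of the rank one terms over all $b$ is $q^d$ times a polynomial, and this determines the term $b=0$ from the others.
\end{enumerate}

\subsubsection{Earlier work}
The comparison of $\II_r$ with $\JJ_r$, the Eisenstein ideal and the invariants $(a,b)$ come from \cite{YZ}. So does the derivation used in \S\ref{ss:walks}, which appears in \cite[\S8.1]{YZ} for reduced divisors. Lemma \ref{l:dim} and Corollary \ref{c:action} are results of \cite{YZ}, reproved here, and Appendix \ref{app} is a condensed form of \cite[\S7]{YZ}.

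Our Theorem \ref{th:rank1} is the rank one case of the higher Siegel--Weil formula of Feng, Yun and Zhang. They proved it for $b\neq0$ with perverse sheaves \cite{FYZ1}, and for $b=0$ by a separate calculation in cohomology \cite{FYZ2}. The second paper also shows that nonsingular special cycles of corank one on unitary shtukas are local complete intersections, which is a close relative of (1). Observation (3) is a numerical form of the modularity proved there in rank one. The lifting argument in Lemma \ref{l:rigid} is the usual rigidity argument for shtukas, going back to Drinfeld, and the plan of computing local lengths is that of \cite{GZ}. What we add is the direct reduction to rank one through (1), and the elementary proofs of (2) and (3).

The method of \cite{YZ} has been extended in \cite{YZ2,HS,Bi}. Liu and Wang \cite{LW,Wang} obtain formulas of the same kind for Rankin--Selberg cycles from geometric Langlands theory and categorical traces. No result of these papers, or of \cite{YZ,FYZ1,FYZ2}, is used below.

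\subsection{Further notation}
We use intersection theory on Deligne--Mumford stacks with rational coefficients \cite{Fu,Vi}. In degrees and lengths, a geometric point is weighted by the inverse of the order of its automorphism group. A point $y\in C(S)$ is identified with its graph, a divisor on $C\times S$. We put $0^0=1$.

\part{The analytic side}

\section{The relative trace formula}

\subsection{The distribution $\JJ_r$}
The algebra $\sH$ is self-adjoint for the positive definite pairing
\[
\langle\phi,\phi'\rangle=\sum_{\cE\in\Bun_G(k)}\frac{\phi(\cE)\phi'(\cE)}{\#\mathrm{Aut}(\cE)}
\]
on $\cA$, which we extend bilinearly to $\cA_\C$. For a character $\chi$ of $\Pic(X)$ and $n\in\mathbb Z$, define $P_n^\chi\in\cA_\C$ by
\[
\langle\phi,P_n^\chi\rangle=\frac1{q-1}\sum_{\cL\in\Pic^n(X)}\chi(\cL)\,\phi(\cL\oplus\cO).
\]
For $f\in\sH$ put
\[
\JJ_r(f)=\sum_{m,n\in\mathbb Z}(m+n)^r\,\langle fP_m^1,P_n^\eta\rangle .
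\]
Proposition \ref{p:J} shows that the sum is finite. Clearly $\JJ_r(f)$ depends only on the action of $f$ on $\cA$. It is $(\log q)^{-r}$ times the distribution denoted $\JJ_r$ in \cite{YZ}.

\subsection{Divisor sums}
Let $l_j$ be the sum of $\eta(E)$ over the effective divisors $E$ of degree $j$. Since $\eta$ sums to zero on $\Pic^j(X)$, we have
\begin{equation}\label{lj}
l_j=\frac1{q-1}\sum_{\cL\in\Pic^j(X)}\eta(\cL)\,q^{h^0(\cL)} .
\end{equation}
By Riemann--Roch, $l_j=0$ unless $0\le j\le2g-2$, and $l_{2g-2}=\eta(\omega_X)q^{g-1}$. On the other hand $\sum l_jq^{-js}=\zeta_{X'}(s)/\zeta_X(s)$ has top coefficient $q^{2g-1}/q^g$. Hence $\eta(\omega_X)=1$.

For a line bundle $\Delta$ of degree $d$ on $X$ and $b\in H^0(\Delta)$, put
\begin{gather*}
R_j(b)=\frac1{q-1}\sum_{\cL\in\Pic^j(X)}\eta(\cL)\,\#\{(u,v)\in H^0(\cL)\times H^0(\Delta\cL^{-1}):uv=b\},\\
\rho_r(b)=\sum_j(d-2j)^rR_j(b).
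\end{gather*}

\begin{lem}\label{l:rho}
Only finitely many $R_j(b)$ are nonzero. If $\eta(\Delta)=-1$, then $\rho_r(b)=0$ for all $b$. If $\eta(\Delta)=1$, then
\begin{align}
\rho_r(b)&=\sum_{0\le E\le\dv(b)}\eta(E)(d-2\deg E)^r&&\text{for }b\ne0,\label{rhob}\\
\rho_r(0)&=2\sum_jl_j\,(d-2j)^r,\label{rho0}\\
\sum_{b\in H^0(\Delta)}\rho_r(b)&=2q^{d+1-g}\sum_jq^{-j}l_j\,(d-2j)^r&&\text{if }d>4g-4.\label{rhosum}
\end{align}
\end{lem}

\begin{proof}
Exchanging $u$ and $v$ gives $R_j(b)=\eta(\Delta)R_{d-j}(b)$, whence the vanishing. For $b\neq0$, sort the pairs by $E=\dv(u)$. For $b=0$ there are $q^{h^0(\cL)}+q^{h^0(\Delta\cL^{-1})}-1$ pairs, so $R_j(0)=l_j+\eta(\Delta)l_{d-j}$ by \eqref{lj}. Finally, suppose $d>4g-4$ and $j\le d/2$. Then $h^0(\Delta\cL^{-1})=d-j+1-g$, so $\sum_bR_j(b)=q^{d-j+1-g}l_j$, which is zero if $j=d/2$. The terms with $j>d/2$ follow by symmetry.
\end{proof}

\subsection{The orbital expansion}

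\begin{prop}\label{p:J}
For every effective divisor $D$ we have $\JJ_r(h_D)=\sum_{a-b=1}\rho_0(a)\rho_r(b)$, where $a,b\in H^0(\cO(D))$.
\end{prop}

\begin{proof}
By the definitions, $\langle h_DP^1_m,P^\eta_n\rangle=\langle P^1_m,h_DP^\eta_n\rangle$ equals
\[
\frac1{(q-1)^3}\sum_{\cL',\cL,\cM}\eta(\cL)\,\#\{\varphi:\cL\cM\oplus\cM\to\cL'\oplus\cO\ :\ \dv(\det\varphi)=D\},
\]
where $\cL'\in\Pic^m(X)$, $\cL\in\Pic^n(X)$ and $\cM\in\Pic(X)$. Change variables to $\cL_1=\cL'\cL^{-1}\cM^{-1}$, $\cL_2=\cL'\cM^{-1}$ and $\Delta=\cL'\cL^{-1}\cM^{-2}$. The entries $\varphi_{11},\varphi_{22},\varphi_{12},\varphi_{21}$ are sections of $\cL_1,\Delta\cL_1^{-1},\cL_2,\Delta\cL_2^{-1}$. We must have $\Delta=\cO(D)$, and normalizing $\det\varphi=1$ cancels one factor $q-1$.

Put $a=\varphi_{11}\varphi_{22}$ and $b=\varphi_{12}\varphi_{21}$. Let $i,j,d$ be the degrees of $\cL_1,\cL_2,\Delta$. Then $\eta(\cL)=\eta(\cL_1)\eta(\cL_2)$, $n=j-i$ and $m=i+j-d$. So the expression is $\sum_{a-b=1}R_i(a)R_j(b)$, and its weight $(m+n)^r$ is $(d-2j)^r$. Now sum over $i$ and $j$.
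\end{proof}

\section{Analytic spectral decomposition}

\subsection{Fourier expansions}
For $e\in H^1(\cL)$ let $\cE_e$ be the corresponding extension of $\cO$ by $\cL$. The constant term of $\phi\in\cA$ is the function $c_\phi(\cL)=q^{-h^0(\cL)}\sum_e\phi(\cE_e)$, and $\phi$ is cuspidal if $c_\phi=0$. Of the $q_x+1$ subsheaves of $\cE_e$ occurring in $h_x$, one contains $\cL$ and the others meet it in $\cL(-x)$. This gives
\begin{equation}\label{const}
c_{h_x\phi}(\cL)=q_x\,c_\phi(\cL(x))+c_\phi(\cL(-x)).
\end{equation}
Hence $\IE\cdot\cA$ consists of cusp forms.

We use two classical facts. The space of cusp forms is finite-dimensional \cite{Ha}. A complex cuspidal eigenform $\phi$ with character $\lambda$ has, after scaling, the expansion \cite{JL,Dr83}
\begin{equation}\label{fourier}
\phi(\cE_e)=\sum_{0\ne\xi\in H^0(\omega_X\cL^{-1})}q^{-\deg\dv(\xi)}\,\lambda(h_{\dv(\xi)})\,\psi(\xi\cdot e),
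\end{equation}
where $\psi$ is a nontrivial character of $k$ and $\xi\cdot e$ is the Serre pairing. In particular $\lambda$ determines $\phi$. By self-adjointness $\lambda$ is real, hence so is $\phi$, and the space of cusp forms in $\cA$ is $\bigoplus_\pi\cA_\pi$.

\begin{lem}\label{l:periods}
Let $\phi$ be as in \eqref{fourier}, and use $\lambda$ to regard the $L$-functions of the corresponding $\pi$ as complex-valued. Then
\begin{align}
\sum_nq^{ns}\langle\phi,P_n^\chi\rangle&=\chi(\omega_X)\,q^{(2g-2)s}L(\pi\otimes\chi^{-1},s+\tfrac12),\label{hecke}\\
\langle\phi,\phi\rangle&=2q^{2g-2}L(\pi,\Ad,1).\label{pet}
\end{align}
\end{lem}

\begin{proof}
For \eqref{hecke}, put $e=0$ in \eqref{fourier} and use \eqref{Lstd}. The second formula is the Rankin--Selberg calculation. By Parseval's identity,
\[
\sum_{\cL\in\Pic^n(X)}\frac{q^{-h^0(\cL)}}{q-1}\sum_{e}\phi(\cE_e)^2=q^{1-g}\sum_{\deg D=2g-2-n}q^{-\deg D}\lambda(h_D)^2 .
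\]
The left side counts, with weight $\phi(\cE)^2$, the bundles $\cE$ equipped with a line subbundle $\cL$ such that $2\deg\cL-\deg\cE=n$. Let $\mathrm{Eis}_s(\cE)=\sum q^{(2\deg\cL-\deg\cE)s}$, summed over all invertible subsheaves $\cL\subset\cE$. It is $\zeta_X(2s)$ times the sum over subbundles. So \eqref{Lad} gives
\[
\langle\phi\,\mathrm{Eis}_s,\phi\rangle=q^{(2g-2)s+1-g}\,\zeta_X(s)L(\pi,\Ad,s).
\]
Let $h=\#\Pic^0(X)$. For large $m\equiv\deg\cE\pmod 2$, there are $h(q^{m+2-2g}-1)/(q-1)$ subsheaves with $\deg\cE-2\deg\cL=m$. Thus $(1-q^{1-s})\mathrm{Eis}_s(\cE)$ tends to $hq^{2-2g}/(2(q-1))$ as $s\to1$, while $(1-q^{1-s})\zeta_X(s)$ tends to $hq^{1-g}/(q-1)$. This proves \eqref{pet}.
\end{proof}

\subsection{The idempotents}

\begin{lem}\label{l:noneis}
The ideal $\fm_\pi$ does not contain $\IE$.
\end{lem}

\begin{proof}
The ring $\Q[\Pic(X)]$ is integral over the image of $\sH$. So if $\IE\subset\fm_\pi$, then after embedding $E_\pi$ in $\C$ we have $\lambda_\pi(h_x)=\chi(x)+q_x\chi(x)^{-1}$ for a character $\chi$ of $\Pic(X)$. Hence
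\[
L(\pi\otimes\chi^{-1},s+\tfrac12)=\zeta_X(s+1)L(\chi^{-2},s).
\]
The left side is entire by \eqref{hecke}. But $\zeta_X(s+1)$ has poles at $0$ and $-1$, and by Weil's Riemann hypothesis the zeros of $L(\chi^{-2},s)$ lie on a single vertical line. This is a contradiction.
\end{proof}

The ideal $\mathfrak a=\IE\cdot\prod_\pi\fm_\pi$ kills $\cA$. By the lemma and the Chinese remainder theorem,
\begin{equation}\label{crt}
\sH/\mathfrak a=\sH/\IE\times\prod_\pi E_\pi .
\end{equation}
Choose $e_\pi\in\sH$ lifting the unit of the factor $E_\pi$. Since $e_\pi\in\IE$, its image in $\cA$ is cuspidal. Being a self-adjoint idempotent, it acts on $\cA$ as the orthogonal projection onto $\cA_\pi$.

\begin{prop}\label{p:spec}
For $f\in\sH$ we have $\JJ_r(fe_\pi)=\Tr_{E_\pi/\Q}\bigl(\lambda_\pi(f)\Lambda_r(\pi)\bigr)$.
\end{prop}

\begin{proof}
The normalized eigenforms $\phi$ attached to the embeddings $E_\pi\to\C$ form an orthogonal basis of $\cA_\pi\otimes\C$. The contribution of $\phi$ to $\sum_{m,n}q^{(m+n)s}\langle fe_\pi P_m^1,P_n^\eta\rangle$ is
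\[
\lambda(f)\sum_{m,n}q^{(m+n)s}\,\frac{\langle\phi,P_m^1\rangle\langle\phi,P^\eta_n\rangle}{\langle\phi,\phi\rangle}
=\lambda(f)\,\frac{|\omega_X|}{2}\,\sL(\pi_{F'},s+\tfrac12),
\]
by Lemma \ref{l:periods} and $\eta(\omega_X)=1$. Differentiate $r$ times at $s=0$.
\end{proof}

\part{The geometric side}

\section{Zigzags and their sections}

Both the Hecke correspondences and their intersections with $\Sht_T\times\Sht_T$ are spaces of sections of diagrams of the following kind. Let $C$ be $X$ or $X'$, and let $Y$ be a Deligne--Mumford stack locally of finite type over $k$.

\begin{defn}
A \emph{zigzag} on $C\times Y$ is a diagram of vector bundles
\[
\cF_0\to\cG_1\leftarrow\cF_1\to\cG_2\leftarrow\cdots\to\cG_r\leftarrow\cF_r\cong\ft\cF_0
\]
in which each arrow is injective, with cokernel a line bundle on the graph of a map $Y\to C$. A \emph{section} over $S\to Y$ is a family $s_i\in H^0(C\times S,\cF_i)$ such that $s_{i-1}=s_i$ in $\cG_i$ and $s_r=\ft s_0$. We write $\cZ\to Y$ for the stack of sections.
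\end{defn}

Let $\cQ$ be the colimit of the diagram from $\cF_0$ to $\cF_r$, formed by successive pushouts. The maps $u:\cF_0\to\cQ$ and $v:\ft\cF_0\to\cQ$ are injective. Their cokernels are successive extensions of the $\cG_i/\cF_{i-1}$ and of the $\cG_i/\cF_i$ respectively. In particular these cokernels are flat over $Y$, so $u$ and $v$ remain injective after base change. Their direct images on $Y$ are vector bundles of rank $r$, which we call $N$ and $N'$. A section of the zigzag is the same as an element $s\in H^0(C\times S,\cF_0)$ with
\begin{equation}\label{sec}
u(s)=v(\ft s).
\end{equation}

\subsection{Local equations}

\begin{lem}\label{l:rigid}
The map $\cZ\to Y$ is affine, of finite type and unramified, and its conormal sheaf is a quotient of the pullback of $N^\vee$. In particular the zero section is open and closed in $\cZ$, and \'etale locally $\cZ$ is cut out in $Y$ by $r$ equations.
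\end{lem}

\begin{proof}
Sections of $\cF_0$ are represented by an affine $Y$-scheme of finite type, and \eqref{sec} is a closed condition.

Let $\Spec R\to Y$ be given, let $I\subset R$ be an ideal with $I^2=0$, and let $s$ solve \eqref{sec} over $R/I$. The $q$-th power map of $R$ factors through a map $R/I\to R$. Pulling $s$ back along it gives a section $\hat s$ of $\ft\cF_0$ over $R$, which equals $\ft\tilde s$ for every lift $\tilde s$ of $s$. Equation \eqref{sec} for a lift thus reads $u(\tilde s)=v(\hat s)$. It has at most one solution, so $\cZ\to Y$ is unramified. It has a solution if and only if the image $o(s)\in I\cdot N_R$ of $v(\hat s)$ in $N_R$ vanishes.

\'Etale locally, $\cZ\to Y$ is now a closed immersion $\Spec A/J\to\Spec A$. Take $R=A/J^2$ and let $s$ be the universal section over $A/J$. Then $o(s)$ is a map $N^\vee\to J/J^2$. Over the quotient of $R$ by its image, $s$ lifts, and so $J$ vanishes there. Hence the map is surjective. It is canonical, so the local maps glue. The last assertion follows from Nakayama's lemma.
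\end{proof}

\subsection{The total number of sections}
For $r=0$ the next result says that a vector space of dimension $n$ over $k$ has $q^n$ elements.

\begin{prop}\label{p:total}
Let $Y$ be smooth and proper of pure dimension $r$. Suppose that on each fiber $H^1(\cF_0)=0$ and $h^0(\cF_0)=n$, and that the complement $\cZ^*$ of the zero section in $\cZ$ is zero-dimensional. Then
\[
\deg c_r(N)+\length(\cZ^*)=q^n\deg c_r(N').
\]
\end{prop}

\begin{proof}
Let $\cV$ and $\cW$ be the direct images of $\cF_0$ and $\cQ$ on $Y$. We have exact sequences of vector bundles
\[
0\to\cV\xrightarrow{u}\cW\to N\to0,\qquad 0\to\Fr^*\cV\xrightarrow{v}\cW\to N'\to0 .
\]
Let $\mathbb P$ be the bundle of lines in $\cV\oplus\cO$. It has dimension $n+r$ and carries a tautological section $(w,t)$ of $\cV(1)\oplus\cO(1)$. Consider the section
\[
t^{q-1}u(w)-v(\Fr^*w)
\]
of the bundle $\cW(q)$, of rank $n+r$. It has no zero on $t=0$, because $v$ is injective on fibers. On $t\neq0$ it is equation \eqref{sec}. So its zero scheme is $\cZ=Y\sqcup\cZ^*$. Along $Y$ its derivative is $u$, so the excess bundle there is $N$. Therefore
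\[
\deg c_{n+r}(\cW(q))=\deg c_r(N)+\length(\cZ^*)
\]
by \cite[\S6.3, \S7.1, \S14.1]{Fu}. On the other hand, the second exact sequence gives
\[
c_{n+r}(\cW(q))=c_n\bigl(\Fr^*(\cV(1))\bigr)\,c_r(N'(q))=q^n\,c_n(\cV(1))\,c_r(N'(q)).
\]
Here $c_n(\cV(1))$ is the class of the locus $w=0$. This is a copy of $Y$ on which $t$ trivializes $\cO(1)$, so the degree is $q^n\deg c_r(N')$.
\end{proof}

\section{Hecke correspondences}\label{s:hecke}

\subsection{The stack $\Sht'_G(h_D)$}
Let $Y$ classify points $x'_1,\dots,x'_r$ of $X'$ and two rank two shtukas $\cE_\bullet,\cE'_\bullet$ with legs $x_i$, modulo simultaneous twisting by $\Pic_X(k)$. It is \'etale over $\Sht'_G\times_{X'^r}\Sht'_G$, hence smooth of pure dimension $3r$. The Hecke correspondence $\Sht'_G(h_D)$ classifies in addition a morphism of shtukas $\varphi_\bullet:\cE_\bullet\to\cE'_\bullet$ whose determinant has divisor $D$.

Put $\cF_i=\cHom(\cE_i,\cE'_i)$ and $\cG_i=\cF_{i-1}+\cF_i$. Let $t$ be a local equation of $x_i$. In suitable local bases both modifications at $x_i$ are $\mathrm{diag}(t^{\pm1},1)$, so that
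\[
\cF_{i-1}=\begin{pmatrix}\cO&\cO\\\cO&\cO\end{pmatrix},\qquad
\cF_i=\begin{pmatrix}\cO&t^{\pm1}\cO\\t^{\mp1}\cO&\cO\end{pmatrix}.
\]
Thus $\cF_\bullet$ is a zigzag on $X\times Y$, and its sections are the morphisms $\varphi_\bullet$. The section $\det\varphi_i$ is independent of $i$ and fixed by Frobenius, so it is locally constant on $\cZ$. Hence $\Sht'_G(h_D)$ is open and closed in $\cZ$.

\begin{lem}\label{l:dim}
The geometric fibers of $\Sht'_G(h_D)\to X'^r$ have dimension at most $r$.
\end{lem}

\begin{proof}
Let $S$ be a smooth connected variety, \'etale over a reduced component of a fiber, and carrying $(\cE_\bullet,\cE'_\bullet,\varphi_\bullet)$. After shrinking $S$, the order of vanishing of each $\varphi_i$ at each geometric point of $D$ is constant on $S$. Let $m_i$ be the sum of these orders. Since $\varphi_r=\ft\varphi_0$, we have $m_r=m_0$.

Along a tangent vector to $S$ the triple $(\cE_r,\cE'_r,\varphi_r)$ is constant, being a Frobenius pullback. Regard all the $\cE_j$ and $\cE'_j$ as lattices in the generic fibers of $\cE_r$ and $\cE'_r$. In the tangent space at a point of $S$, let $\Theta_i$ be the subspace along which these lattices are constant for all $j\geq i$. Then $\Theta_r$ is the whole space and $\Theta_0=0$. So it suffices to prove
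\[
\dim\Theta_i/\Theta_{i-1}\le1+m_i-m_{i-1}.
\]

If $\mu_i=-1$, twist $\cE_{i-1}$ and $\cE'_{i-1}$ by $\cO(-x_i)$. In either case they become the preimages of lines $L\subset\cE_i|_{x_i}$ and $L'\subset\cE'_i|_{x_i}$. So $\Theta_i/\Theta_{i-1}$ embeds in the tangent space of $\mathbb P^1\times\mathbb P^1$ at $(L,L')$, which settles the case $m_{i-1}<m_i$. Otherwise write $\varphi_i=t^m\gamma$, where the value $\bar\gamma$ of $\gamma$ at $x_i$ is nonzero. Since $t\cE_i\subset\cE_{i-1}$, we have $m_{i-1}\le m_i+1$. Two cases remain.

If $m_{i-1}=m_i+1$, then $\gamma(\cE_{i-1})\subset t\cE'_{i-1}$. This forces
\begin{equation}\label{node}
L=\ker\bar\gamma,\qquad L'=\operatorname{im}\bar\gamma
\end{equation}
on $S$. As $\bar\gamma$ is constant along $\Theta_i$, we get $\Theta_i=\Theta_{i-1}$.

If $m_{i-1}=m_i$, then $\bar\gamma(L)\subset L'$ on $S$. This equation defines a curve in $\mathbb P^1\times\mathbb P^1$, which is smooth at $(L,L')$ unless \eqref{node} holds. After shrinking $S$, \eqref{node} holds either everywhere or nowhere. In both cases $\dim\Theta_i/\Theta_{i-1}\le1$.
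\end{proof}

\begin{prop}\label{p:lci}
The map $\iota:\Sht'_G(h_D)\to Y$ is a regular local immersion of codimension $r$, with normal bundle $\iota^*N$.
\end{prop}

\begin{proof}
By Lemma \ref{l:dim} the source has codimension at least $r$ in the smooth stack $Y$. By Lemma \ref{l:rigid} it is locally cut out by $r$ equations. So these form a regular sequence and the conormal sheaf is locally free of rank $r$. The surjection from $\iota^*N^\vee$ onto it is then an isomorphism.
\end{proof}

\subsection{The Hecke action}
The projection $\Sht'_G(h_D)\to\Sht'_G$ recording $\cE'_\bullet$ is proper, being closed in a product of relative Quot schemes. Replacing $\varphi_\bullet$ by its adjugate $\cE'_\bullet\to\cE_\bullet(D)$ is an involution which exchanges the two projections. So the fundamental cycle of $\Sht'_G(h_D)$, of pure dimension $2r$, defines a self-adjoint operator on $\mathrm{Ch}_{c,r}(\Sht'_G)_\Q$. It also defines a cohomological correspondence over $X'^r$, and hence a self-adjoint operator on $V$ compatible with cycle classes.

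\begin{cor}\label{c:action}
These operators define actions of $\sH$.
\end{cor}

\begin{proof}
The composite of the correspondences for $h_D$ and $h_{D'}$, and the correspondence for $h_Dh_{D'}$, are $2r$-dimensional classes on the image of $\Sht'_G(h_{D+D'})$. By Lemma \ref{l:dim}, such a class is determined by its restriction to the open set where the legs avoid $D+D'$. There all the correspondences are finite \'etale, and the required equality is the count of lattices which defines the product in $\sH$.
\end{proof}

\section{Special cycles in rank one}

\subsection{The cycles $\cZ_r(b)$}
Let $\Delta$ be a line bundle of degree $d$ on $X$. Let $\cP_r(\Delta)$ classify the following data over $S$:
\begin{itemize}
\item points $y_1,\dots,y_r\in X'(S)$;
\item a line bundle $\cK_0$ on $X'\times S$ with an isomorphism $\Nm\cK_0\cong\Delta$;
\item an isomorphism $\cK_r\cong\ft\cK_0$ compatible with norms, where $\cK_i=\cK_{i-1}(\sigma y_i-y_i)$.
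\end{itemize}

\begin{lem}\label{l:H90}
Let $y_i=x'_i$ if $\mu_i=1$ and $y_i=\sigma x'_i$ if $\mu_i=-1$. Then $\cL_\bullet\mapsto\sigma^*\cL_\bullet\otimes\cL_\bullet^{-1}$ is an isomorphism $\Sht_T\cong\cP_r(\cO)$.
\end{lem}

\begin{proof}
The map $z\mapsto\sigma(z)/z$ identifies the torus $T=(\mathrm{Res}_{X'/X}\mathbb G_m)/\mathbb G_m$ with the kernel of the norm. So it identifies $\Bun_T=\Pic_{X'}/\Pic_X$ with the stack of line bundles with trivialized norm. A point of $\cP_r(\cO)$ therefore amounts, \'etale locally, to the legs, a line bundle $\cL_0$ modulo $\Pic_X$, and an isomorphism $\cL_0(\sum\mu_ix'_i)\cong\ft\cL_0\otimes\nu^*\cM$. Here $\deg\cM=0$ because $\sum\mu_i=0$. By Lang's theorem we can trivialize $\cM$ by twisting $\cL_0$, and the remaining ambiguity is $\Pic_X(k)$.
\end{proof}

In the rest of this section assume $\eta(\Delta)=1$, and write $\Delta=\Nm\cJ$ for a line bundle $\cJ$ on $X'$. Twisting by $\cJ$ gives $\cP_r(\cO)\cong\cP_r(\Delta)$, so $\cP_r(\Delta)$ is smooth and proper of pure dimension $r$.

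The $\cK_i$ form a zigzag, with $\cG_i=\cK_{i-1}(\sigma y_i)=\cK_i(y_i)$. For a section $\beta_\bullet$ of it, $\Nm\beta_i$ is independent of $i$ and fixed by Frobenius. So the stack of sections is a disjoint union of open and closed substacks $\cZ_r(b)$, indexed by $b=\Nm\beta_0\in H^0(X,\Delta)$. The substack $\cZ_r(0)$ has the same points as the zero section, so by Lemma \ref{l:rigid} it equals the zero section. Put
\[
\delta_r(b)=\length\cZ_r(b)\quad(b\ne0),\qquad\delta_r(0)=\deg c_r(N).
\]

\begin{thm}\label{th:rank1}
For $b\ne0$ the stack $\cZ_r(b)$ is a finite $k$-scheme. For all $b\in H^0(X,\Delta)$ we have $\delta_r(b)=\rho_r(b)$.
\end{thm}

The proof occupies the next three subsections.

\subsection{Local lengths}
Let $b\ne0$ and $B=\dv(b)$. A point of $\cZ_r(b)$ is determined, up to unique isomorphism, by the $y_i$ and the divisors $B_i=\dv(\beta_i)$. So $\cZ_r(b)$ is the scheme of tuples $(B_0,y_1,\dots,y_r)$, with $B_0$ an effective divisor of degree $d$ on $X'$, such that
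\begin{enumerate}
\item $y_i\le B_{i-1}$ for each $i$, where $B_i=B_{i-1}-y_i+\sigma y_i$;
\item $B_r=\ft B_0$;
\item $\nu_*B_0=B$.
\end{enumerate}
It has finitely many geometric points, so it is finite. Conditions (1) and (2) force $\nu_*B_0$ to be fixed by Frobenius. Hence (3) is open and closed, and plays no part in the local equations.

\begin{lem}\label{l:length}
The length of $\cZ_r(b)\otimes\bar k$ at a point $(B_0,y_1,\dots,y_r)$ is $\prod_{i=1}^r\mult_{y_i}(B_{i-1})$.
\end{lem}

\begin{proof}
We use the weighted B\'ezout formula. Give the variables of $\bar k[[z_1,\dots,z_n]]$ positive weights $w_j$. If the lowest weight parts of $f_1,\dots,f_n$ have weights $e_i$ and no common zero except the origin, then the quotient by the $f_i$ has length $\prod e_i/\prod w_j$. The substitution $z_j\mapsto z_j^{w_j}$ reduces this to \cite[Corollary 12.4]{Fu}.

Choose $t\in F$ with a simple zero at each point of $B$. It is a local parameter at every $z\in X'(\bar k)$ above $B$, and it is compatible with $\sigma$ and with Frobenius. A deformation of $B_0$ is given by polynomials
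\[
P_{0,z}=t^m+c_{z,1}t^{m-1}+\dots+c_{z,m},\qquad m=\mult_z(B_0),
\]
and a deformation of $y_i$ by a value $u_i$ of $t$. This gives $d+r$ variables. Assign weight $j$ to $c_{z,j}$, and weight $1$ to $u_i$ and $t$. Define homogeneous polynomials $P_{i,z}$ recursively, as follows. The polynomial $P_{i,y_i}$ is the Euclidean quotient of $P_{i-1,y_i}$ by $t-u_i$; we put $P_{i,\sigma y_i}=(t-u_i)P_{i-1,\sigma y_i}$; the others are unchanged. Conditions (1) and (2) become the $d+r$ equations
\[
P_{i-1,y_i}(u_i)=0,\qquad \mathrm{coef}_j(P_{r,\Fr z})-c_{z,j}^{\,q}=0,
\]
where $\mathrm{coef}_j$ denotes the coefficient of weight $j$.

Drop the terms $c_{z,j}^q$, which have weight $qj>j$. We claim that the remaining homogeneous equations have only the trivial solution in $\bar k$. At a solution, every $P_{r,z}$ is a power of $t$. Since $t-u_r$ divides $P_{r,\sigma y_r}$, we get $u_r=0$, and then every $P_{r-1,z}$ is a power of $t$. Descending induction proves the claim.

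So the formula applies. The equations $\mathrm{coef}_j(P_{r,\Fr z})$ have the same weights as the variables $c_{z,j}$, and these cancel. What remains is the product of the weights $\mult_{y_i}(B_{i-1})$ of the first $r$ equations.
\end{proof}

\subsection{Counting walks}\label{ss:walks}
In the polynomial ring over $\Q$ on the set $X'(\bar k)$, regard an effective divisor $B'$ as a monomial $[B']$. Let $\Sigma$ be the span of the monomials with $\nu_*B'=B$. Frobenius acts on $\Sigma$. So does the derivation $\partial$ with $\partial z=\sigma z$, for which
\[
\partial[B']=\sum_y\mult_y(B')\,[B'-y+\sigma y].
\]
By Lemma \ref{l:length}, $\delta_r(b)$ is the sum over $B_0$ of the coefficient of $[\Fr B_0]$ in $\partial^r[B_0]$. That is,
\[
\delta_r(b)=\Tr(\Fr^{-1}\partial^r\mid\Sigma).
\]
Choose a point $z_x$ above each geometric point $x$ of $B$. The space $\Sigma$ has a basis
\[
\prod_x(z_x-\sigma z_x)^{\mult_x(E)}(z_x+\sigma z_x)^{\mult_x(B-E)},
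\]
indexed by the divisors $0\le E\le B$ over $\bar k$. On this vector $\partial$ has eigenvalue $d-2\deg E$. Frobenius permutes the lines spanned by these vectors, and it fixes the line of $E$ exactly when $E$ is defined over $k$. It then acts by $\eta(E)$, because it multiplies the product of the $z_x-\sigma z_x$ over a closed point by $1$ or $-1$ according as that point is split or inert. Comparing with \eqref{rhob}, we get $\delta_r(b)=\rho_r(b)$ for $b\ne0$.

\subsection{The term $b=0$}
The bundles $N$ and $N'$ are filtered, with graded pieces $\cK_i|_{\sigma y_i}$ and $\cK_{i-1}|_{y_i}$ respectively. Twisting by $\cJ$ adds to the Chern class of each piece a pullback of $c_1(\cJ)$. Since $\Pic^0(X')$ is finite, $c_1(\cJ)$ is $d$ times a fixed class in $\Pic(X')_\Q$. So there are polynomials $c$ and $c'$, independent of $\Delta$, such that
\[
\delta_r(0)=c(d),\qquad\deg c_r(N')=c'(d).
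\]
For $d>4g-4$ we have $H^1(\cK_0)=0$ and $h^0(\cK_0)=d+2-2g$. Proposition \ref{p:total} and \S\ref{ss:walks} then give
\[
c(d)+\sum_{b\ne0}\rho_r(b)=q^{d+2-2g}c'(d).
\]
Subtract \eqref{rhosum} and use \eqref{rho0}. We find that the polynomial
\[
c(d)-2\sum_jl_j(d-2j)^r
\]
agrees, for infinitely many positive $d$, with $q^d$ times a polynomial. Both polynomials must vanish. So $\delta_r(0)=\rho_r(0)$ in every degree, and Theorem \ref{th:rank1} is proved.\qed

\part{The comparison}

\section{The key identity}

\begin{thm}\label{th:key}
For all $f\in\sH$ we have $\II_r(f)=\JJ_r(f)$.
\end{thm}

\begin{proof}
We may take $f=h_D$. Put $\Delta=\cO(D)$.

\emph{The intersection as a pullback.} Let $Y_T$ be the fiber product of $Y$ and $\Sht_T\times\Sht_T$ over $\Sht'_G\times\Sht'_G$. It classifies pairs $(\cL_\bullet,\cL'_\bullet)$ of rank one shtukas on $X'$ with the same legs, modulo simultaneous twisting by $\Pic_X(k)$. It is \'etale over $X'^r$, so the fiber product is transversal. By the projection formula, $\II_r(h_D)$ is the intersection number of $\Sht'_G(h_D)$ with $\Sht_T\times\Sht_T$. By Proposition \ref{p:lci} and the commutativity and functoriality of Gysin maps \cite[\S\S6.4--6.5]{Fu},
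\[
\II_r(h_D)=\deg\iota^![Y_T].
\]
The class $\iota^![Y_T]$ lives on $M=\Sht'_G(h_D)\times_YY_T$.

\emph{The stack $M$.} On $Y_T$ the zigzag of \S\ref{s:hecke} splits:
\begin{equation}\label{split}
\cHom(\nu_*\cL_i,\nu_*\cL'_i)=\nu_*\cJ\oplus\nu_*\cK_i,\qquad
\cJ=\cL'_i\otimes\cL_i^{-1},\quad\cK_i=\sigma^*\cL'_i\otimes\cL_i^{-1}.
\end{equation}
Here $\cJ$ is independent of $i$, so it is a shtuka without legs. Also $\cK_i=\cK_{i-1}(\sigma y_i-y_i)$, with $y_i$ as in Lemma \ref{l:H90}. A morphism $\varphi_\bullet$ is thus a pair $(\alpha,\beta_\bullet)$ of sections. Over $X'$ it has matrix $\left(\begin{smallmatrix}\alpha&\sigma^*\beta\\\beta&\sigma^*\alpha\end{smallmatrix}\right)$, so
\[
\det\varphi=\Nm\alpha-\Nm\beta
\]
as a section of $\Nm\cJ=\Nm\cK_i$. This section has divisor $D$ if and only if some isomorphism $\Nm\cJ\cong\Delta$ carries it to $1$. The isomorphism is then unique, and so compatible with Frobenius.

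If $\eta(\Delta)=-1$ there is no such $\cJ$. Then $\II_r(h_D)=0$, and $\JJ_r(h_D)=0$ by Lemma \ref{l:rho} and Proposition \ref{p:J}. So assume $\eta(\Delta)=1$. The stack of points of $Y_T$ together with a Frobenius-compatible isomorphism $\Nm\cJ\cong\Delta$ is \'etale over $Y_T$. Since $\cK_i=\sigma^*\cJ\otimes\sigma^*\cL_i\otimes\cL_i^{-1}$, Lemma \ref{l:H90} identifies this stack with $\cP_0(\Delta)\times\cP_r(\Delta)$, by $(\cJ,\cK_\bullet)$. Therefore
\[
M=\coprod_{a-b=1}\cZ_0(a)\times\cZ_r(b),
\]
where $\cZ_0(a)$ is a finite groupoid of cardinality $\delta_0(a)$.

\emph{The contributions.} A term with $b\ne0$ is zero-dimensional. It is locally cut out in the smooth $r$-dimensional stack $Y_T$ by the $r$ equations defining $\iota$. So it contributes its length $\delta_0(a)\delta_r(b)$ \cite[Proposition 7.1]{Fu}.

The term with $b=0$ is $\cZ_0(1)\times\cP_r(\Delta)$, which is \'etale over $Y_T$. By the excess intersection formula \cite[Theorem 6.3]{Fu}, it contributes the top Chern class of the normal bundle of $\iota$. By Proposition \ref{p:lci} and \eqref{split}, this is the bundle $N$ of the zigzag $\cK_\bullet$. So the contribution is $\delta_0(1)\delta_r(0)$.

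Summing, and applying Theorem \ref{th:rank1} (for $0$ and for $r$) and Proposition \ref{p:J}, we get
\[
\II_r(h_D)=\sum_{a-b=1}\delta_0(a)\delta_r(b)=\sum_{a-b=1}\rho_0(a)\rho_r(b)=\JJ_r(h_D).\qedhere
\]
\end{proof}

\begin{remark}
For $D=0$ and $r>0$, only the term $b=0$ survives. We obtain
\[
(Z,Z)=2^{r+1}(\log q)^{-r}L^{(r)}(\eta,0).
\]
The constant in \cite[Theorem 1.8]{YZ} is given as $2^{r+2}$. The difference lies in the term $a=0$, which contributes the constant $2L(\eta,0)$ to Jacquet's distribution and so nothing to its derivatives. The main theorems are not affected.
\end{remark}

\section{Proof of the main theorems}

\subsection{Proof of Theorems \ref{th:W} and \ref{th:cycle}}\label{ss:pfcycle}
By self-adjointness and Theorem \ref{th:key},
\begin{equation}\label{pairing}
(fZ,f'Z)=\JJ_r(ff')\qquad(f,f'\in\sH).
\end{equation}
This vanishes for $f\in\mathfrak a$, since $\mathfrak a$ kills $\cA$. So $W$ is a cyclic module over the product ring \eqref{crt}, which acts by self-adjoint operators. Theorem \ref{th:W} follows, and $Z_\pi=e_\pi Z$. For all $f\in\sH$, Proposition \ref{p:spec} gives
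\[
(fZ_\pi,Z_\pi)=\JJ_r(fe_\pi^2)=\Tr_{E_\pi/\Q}\bigl(\lambda_\pi(f)\Lambda_r(\pi)\bigr).
\]
By the definition of $(\cdot,\cdot)_\pi$, this says that $(Z_\pi,Z_\pi)_\pi=\Lambda_r(\pi)$.\qed

\subsection{Proof of Theorem \ref{th:coh}}\label{ss:pfcoh}
The cycle class map respects the pairings and the Hecke action. So \eqref{pairing} holds in $V$ for $f,f'\in\sH_\ell$. Let $\fm$ be the ideal attached to $(\pi,\lambda)$. The module $V\oplus(\cA\otimes\Ql)$ is killed by a product of powers of $\IE$ and of finitely many maximal ideals not containing $\IE$, one of which is $\fm$. By the Chinese remainder theorem there is $e\in\sH_\ell$ which acts on this module as the projection to its $\fm$-primary part.

Then $e$ carries the class of $Z$ to $Z_{\pi,\lambda}$, and $e^2$ acts on $\cA\otimes\Ql$ as $ee_\pi$. By Proposition \ref{p:spec}, for $f\in\sH_\ell$,
\[
(fZ_{\pi,\lambda},Z_{\pi,\lambda})=\JJ_r(fee_\pi)=\Tr_{E_{\pi,\lambda}/\Ql}\bigl(\lambda_\pi(f)\Lambda_r(\pi)\bigr).
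\]
Every $a\in E_{\pi,\lambda}$ acts on $V_\fm$ through some $f$ with image $a$ in $E_{\pi,\lambda}$. The theorem follows.\qed

\appendix

\section{Cohomological spectral decomposition}\label{app}

We prove Theorem \ref{th:V} by the method of \cite[\S7]{YZ}, omitting the finite generation statements, which we do not need. We work over $\bar k$. Let $\kappa:\Sht'_G\to X'^r$ be the projection, and let $\bar\xi$ be a geometric generic point of $X'^r$.

\subsection{Horocycles}
Let $n=(n_0,\dots,n_r)$ be integers with $n_r=n_0$ and $n_i-n_{i-1}=\pm1$. Let $\Sht_B^n$ classify points of $\Sht'_G$ together with line subbundles $\cL_i\subset\cE_i$, respected by the shtuka structure, such that $2\deg\cL_i-\deg\cE_i=n_i$. The line bundles $\cM_i=\cHom(\cE_i/\cL_i,\cL_i)$ form a rank one shtuka with degrees $n_i$. This gives a map $\Sht^n_B\to\Sht^n_H$ to the stack of such shtukas, which is proper and \'etale over $X'^r$. We use the theorem of Drinfeld and Varshavsky that $\Sht^n_{B,\bar\xi}\to\Sht'_{G,\bar\xi}$ is finite for every $n$ \cite[Proposition 5.7]{Va}.

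Let $\inst(\cE)$ be the maximum of $2\deg\cL-\deg\cE$ over the line subbundles of $\cE$. It changes by $\pm1$ at each leg. So the open substack $U\subset\Sht'_G$ on which $\inst(\cE_i)\le2g-2$ for some $i$ is of finite type. Call $n$ \emph{deep} if $n_i>2g-2$ for all $i$.

\begin{lem}\label{l:horo}
The complement of $U$ is stratified by the $\Sht^n_B$ with $n$ deep. For such $n$, the map $\Sht^n_B\to\Sht^n_H$ is smooth of relative dimension $r/2$, and the compactly supported direct image of $\Ql$ under it is $\Ql(-r/2)[-r]$.
\end{lem}

\begin{proof}
Outside $U$, let $\cL_i\subset\cE_i$ be the Harder--Narasimhan subbundle and let $n_i=\inst(\cE_i)>0$. Any other line subbundle $\cL$ has $2\deg\cL-\deg\cE_i\le-n_i$. For the saturation of $\cL_{i-1}$ this invariant is $n_{i-1}\pm1\geq0$, so the saturation is $\cL_i$. The first assertion thus follows from the Harder--Narasimhan stratification of $\Bun_G$.

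For deep $n$ we have $H^1(\cM_i)=0$, so each $\cE_i$ splits, locally on the base. Once splittings are chosen, the $i$-th modification is determined by its off-diagonal entry. This is an arbitrary section of $\cM_{i-1}+\cM_i$, the larger of the two bundles. Changing the splittings by $s_i\in H^0(\cM_i)$, where $s_r=\ft s_0$, adds $\pm(s_i-s_{i-1})$ to this entry. Hence, locally on $\Sht^n_H$, the stack $\Sht_B^n$ is the quotient of the vector bundle $\bigoplus_{i=1}^rH^0(\cM_{i-1}+\cM_i)$ by an action of the vector group $\bigoplus_{i=0}^{r-1}H^0(\cM_i)$. The ranks differ by the number of $i$ with $n_i>n_{i-1}$, which is $r/2$. The lemma follows. (For $r=0$ the fibers are classifying stacks of finite groups.)
\end{proof}

\begin{lem}\label{l:ct}
If $f\in\IE$ and $v\in H^r_c(\Sht'_{G,\bar\xi},\Ql)$, then $fv$ restricts to zero on $\Sht^n_{B,\bar\xi}$ for every deep $n$.
\end{lem}

\begin{proof}
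For any $n$ and any point $\cM$ of $\Sht_H^n$ over $\bar\xi$, let $\cB(\cM)$ be the fiber of $\Sht^n_B$ over $\cM$. It is finite over $\Sht'_{G,\bar\xi}$. Let $x$ be a closed point of $X$; the legs avoid $x$. Pushout along $\cL_i\to\cL_i(x)$ identifies $\cB(\cM)$ with the stack of points $(\cE',\cL')$ of $\cB(\cM(x))$ together with a Frobenius-stable line in $\cE'|_x$ complementary to $\cL'|_x$. So $\cB(\cM)\to\cB(\cM(x))$ is finite \'etale of degree $q_x$. By Lemma \ref{l:horo}, every $\cB(\cM)$ is therefore smooth of pure dimension $r/2$, and we may define $c_v(\cM)=\int_{\cB(\cM)}v$.

The restriction of the correspondence $h_x$ to $\cB(\cM)$ classifies Frobenius-stable lines in $\cE|_x$. The part where the line is $\cL|_x$ is a copy of $\cB(\cM)$, which maps to $\cB(\cM(x))$ by the pushout. The rest is $\cB(\cM(-x))$. Hence, as in \eqref{const},
\[
c_{h_xv}(\cM)=q_x\,c_v(\cM(x))+c_v(\cM(-x)).
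\]
It follows that $c_{fv}=0$ for $f\in\IE$. For deep $n$, integration on $H^r_c(\cB(\cM))$ is injective by Lemma \ref{l:horo}, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:V}}
Let $U'$ run over the open substacks of finite type which contain $U$ and are unions of $U$ and deep strata. Let $\cR^j$ and $\cR^j_\partial$ be the inductive limits of the sheaves $R^j\kappa_!\Ql$ formed on $U'$ and on $U'\setminus U$. We have exact sequences of ind-constructible sheaves on $X'^r$
\[
R^j(\kappa|_U)_!\Ql\longrightarrow\cR^j\longrightarrow\cR^j_\partial .
\]
By Lemma \ref{l:horo}, $\cR^j_\partial=0$ for $j\ne r$, and $\cR^r_\partial$ is an increasing union of local systems.

Over $\bar\xi$ each deep stratum is closed, so $(U'\setminus U)_{\bar\xi}$ is the disjoint union of its strata. By Lemma \ref{l:ct}, for $f\in\IE$ the composite
\[
\cR^r\xrightarrow{f}\cR^r\longrightarrow\cR^r_\partial
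\]
vanishes at $\bar\xi$. It therefore vanishes, because its target is a union of local systems. So for every $j$, the subsheaf $\IE\cR^j$ lies in the image of $R^j(\kappa|_U)_!\Ql$. Constructible sheaves are noetherian, so $\IE\cR^j$ is constructible.

Now use the Hecke-equivariant Leray spectral sequence for $\kappa$. It shows that $V$ has a finite filtration by submodules in which each graded piece is finite-dimensional or killed by $\IE$. Refine the finite-dimensional pieces into simple modules. Each of these is either killed by $\IE$ or is $\sH_\ell/\fm$ with $\fm+\IE\sH_\ell=\sH_\ell$. The Chinese remainder theorem gives the decomposition of Theorem \ref{th:V}, and it is orthogonal because $\sH$ is self-adjoint.\qed

\end{document}
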